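\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\g{\mathfrak g}\def\calG{\mathscr G}\def\calE{\mathscr E}\def\calL{\mathscr L}
\def\Tr{\mathrm{Tr}}\def\sgn{\mathrm{sgn}}\def\Aut{\mathrm{Aut}}
\def\Conf{\mathrm{Conf}}\def\bConf{\overline{\mathrm{Conf}}}\def\ve{\varepsilon}

\begin{document}
\title[Arithmeticity of Chern--Simons perturbation theory]
{Arithmeticity of Chern--Simons perturbation theory on closed 3-manifolds by counting graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the arithmeticity conjecture of Dimofte, Gukov, Lenells and Zagier for the Feynman diagram expansion of Chern--Simons theory around an acyclic flat connection on a closed 3-manifold. Every coefficient beyond one loop is an algebraic number, and for the holonomy of a hyperbolic structure it belongs to the invariant trace field. We bound the denominators in terms of the torsion in the twisted cohomology, and we show that the series is Gevrey-1 together with all of its Galois conjugates. We also determine the growth of each coefficient in cyclic coverings. The main tool is a formula that expresses the coefficient as a finite weighted count of graphs in the manifold.
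\end{abstract}
\maketitle

\section{Introduction}

Chern--Simons perturbation theory associates numbers $Z_1,Z_2,\ldots$ to a closed framed 3-manifold $M$ with an acyclic flat connection (\cite{AS,Ko,BC}; see \cite{CS,KL} for the treatment of self-loops). The number $Z_n$ is the $(n+1)$-loop term of the free energy. It is a sum of integrals over the configuration space of $2n$ points in $M$, one for each connected trivalent graph. The integrands are built from a Green's form, and a single integral has no apparent arithmetic meaning. Nevertheless, the following two predictions have been made.
\begin{enumerate}
\item (Arithmeticity conjecture, \cite{DGLZ}) The numbers $Z_n$ are algebraic. For the holonomy of a hyperbolic structure they lie in the trace field.
\item The series $\sum_n Z_n\hbar^n$ is Gevrey-1, that is, its Borel transform converges near the origin. This is presupposed by the resurgence conjectures for Chern--Simons theory (e.g., \cite{Ga}).
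\end{enumerate}
For the trivial connection on a homology sphere, the integrals are known to give rational invariants (\cite{KT,Les}), and Garoufalidis--L\^e \cite{GL} proved a Gevrey bound for the LMO invariant. For cusped hyperbolic manifolds, there is a series defined from an ideal triangulation whose coefficients are in the trace field by construction (\cite{DG,GSW}), but its relation to configuration space integrals is conjectural. At a nontrivial connection, the closest results concern the two-loop term. Fukaya \cite{Fu} proposed to compute it by Morse homotopy, and Shimizu \cite{Sh} gave such a description for $SU(2)$, from which algebraicity of that term can be read off. As far as we know, neither (1) nor (2) has been proved to all orders at a nontrivial acyclic connection.

In this paper, we prove (1) and (2) for all closed 3-manifolds and all complex semisimple gauge groups. We use the idea of Watanabe's work \cite{Wa1} on surface bundles over $S^1$. Following Lescop's equivariant theory, he puts on each edge of a graph its own 4-dimensional chain with coefficients in $\Q(t)$, and on each self-loop a 1-cycle. The invariant becomes a count of graphs, and its denominators are the ones needed to construct a single chain, essentially the Alexander polynomial. We replace $\Q(t)$ by a ring over which the flat connection is defined. Since $M$ need not be fibered, our chains are simplicial and are not made of AL-paths. The use of different propagators on different edges, and of forms dual to transversal chains, is due in the untwisted case to \cite{KT,Les}. Chains with coefficients in an acyclic system of Lie algebras were used for the $\Theta$-graph in \cite{Wa2}.

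There are three results. First, $Z_n$ is a weighted count of a finite set of graphs in $M$, and this set does not depend on the connection (Proposition~\ref{prop:count}). Hence $Z_n$ is algebraic and commutes with Galois conjugation (Theorem~\ref{thm:main}), it lies in the invariant trace field in the hyperbolic case (Corollary~\ref{cor:hyp}), and its denominator is controlled by twisted torsion (Theorem~\ref{thm:den}). Next, every conjugate of $Z_n$ is at most $A^n n!$ in absolute value (Theorem~\ref{thm:main}(3)). Here the number of graphs in $M$ with prescribed edge coordinates is estimated by real algebraic geometry. Exponential bounds for Kontsevich's weights in deformation quantization \cite{ADS} are of a similar nature. Finally, we return to coefficients in rational functions and show that $Z_n$ of the $m$-fold cyclic covering is an algebraic multiple of $m$, up to an exponentially small error (Theorem~\ref{thm:cover}). Garoufalidis--Yoon \cite{GY} found this behavior for the series defined by triangulations.

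\subsection{Conventions}
Throughout, $M$ is a closed connected oriented smooth 3-manifold with a fixed framing. Cells of codimension 2 are cooriented. Let $X$ be a compact oriented manifold, $S\subset X$ a compact subpolyhedron and $\calE$ a local system. By Lefschetz duality, a cycle of codimension 2 in $(S,S\cap\partial X)$ with coefficients in $\calE$ determines a class in $H^2(X,X\setminus S;\calE)$, called its \emph{dual class}. We coorient the boundary of the cycle so that its dual class is the restriction of this class to $\partial X$.

\subsection{Organization}
Graphs, local systems and propagators are recalled in \S\ref{s:prelim}. In \S\ref{s:results}, we define $Z_n$ and state the theorems. In \S\ref{s:inv}, we show that the propagator may be chosen separately on each edge. The counting formula and its arithmetic consequences are proved in \S\ref{s:count}, the Gevrey bound in \S\ref{s:growth}, and the result on coverings in \S\ref{s:cover}.

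\section{Preliminaries}\label{s:prelim}

\subsection{Graphs}
Call the elements of $\{1,\ldots,3n\}\times\{-,+\}$ \emph{half-edges} and those of $\{1,\ldots,2n\}\times\{1,2,3\}$ \emph{slots}. A bijection $\beta$ from half-edges to slots defines a trivalent graph with vertices $1,\ldots,2n$. Its edge $e$ runs from the vertex $i(e)$ of the slot $\beta(e,-)$ to the vertex $j(e)$ of the slot $\beta(e,+)$. Self-loops and multiple edges are allowed. Let $\sgn(\beta)$ be the sign of $\beta$ with respect to the lexicographic orders, and let $\calG_n$ be the set of those $\beta$ whose graph is connected. The group $\mathfrak S_3\wr\mathfrak S_{2n}$ permutes the slots and acts freely on $\calG_n$. We fix a set $\calG'_n$ of representatives of the orbits. Then
\begin{equation}\label{eq:number}
\frac{|\calG'_n|}{2^{3n}(3n)!}\leq\frac{(6n)!}{(2n)!\,(3n)!}\leq 3^{6n}\,n!.
\end{equation}

\subsection{Local systems of Lie algebras}
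Let $\g$ be a local system of complex semisimple Lie algebras on $M$, for example the adjoint system of a flat connection. We always assume that it is \emph{acyclic}, i.e., $H^*(M;\g)=0$. Let $B$ be the Killing form, let $c\in\g\otimes\g$ be its inverse, and put $f(u,v,w)=B([u,v],w)$. The tensors $c$ and $f$ are parallel, $c$ is symmetric, and $f$ is alternating. The Jacobi identity implies
\begin{equation}\label{eq:jacobi}
\sum_{\sigma\in\mathfrak S_4}\sgn(\sigma)\,B([u_{\sigma(1)},u_{\sigma(2)}],[u_{\sigma(3)},u_{\sigma(4)}])=0.
\end{equation}

Let $x_1,\ldots,x_{2n}\in M$ and $w_e\in\g_{x_{i(e)}}\otimes\g_{x_{j(e)}}$. Insert the two factors of each $w_e$ in the slots $\beta(e,-)$ and $\beta(e,+)$, apply $f$ at every vertex, and multiply by $\sgn(\beta)$. The resulting number is denoted by $\Tr_\beta(w_1,\ldots,w_{3n})$. We extend $\Tr_\beta$ to 2-forms by the wedge product.

We say that $\g$ is \emph{defined over} a subfield $K\subset\C$ if $\g=V\otimes_K\C$ for a local system $V$ of Lie algebras over $K$. For $\sigma\in\Aut(\C)$, the conjugate system $\g^\sigma=\g\otimes_{\C,\sigma}\C$ is again acyclic.

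\begin{Lem}\label{lem:field}
The system $\g$ is defined over a number field.
\end{Lem}
\begin{proof}
The fiber $\g_0$ has a split $\Q$-form, so that $\mathrm{Hom}(\pi_1M,\Aut(\g_0))$ is an affine variety over $\Q$. Since $H^1(M;\g)=0$, the conjugacy class of the monodromy is open in this variety (\cite{We}). Hence it contains a point with algebraic coordinates.
\end{proof}

\subsection{Compactification of configuration spaces}\label{ss:FM}
We use the following properties of the compactification $\bConf_k(M)$ of the space $\Conf_k(M)$ of $k$ distinct points (\cite{AS,Les}). It is a compact oriented manifold with corners. The space $C=\bConf_2(M)$ is the real blow-up of $M\times M$ along the diagonal, and the framing gives $\partial C=M\times S^2$. The projections $p_i:\bConf_k(M)\to M$ and $p_{ij}:\bConf_k(M)\to C$ are smooth. Each open stratum is mapped by $p_{ij}$ either into $\partial C$ or into the interior of $C$.

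The open faces of codimension one correspond to the subsets $J\subset\{1,\ldots,k\}$ with $|J|\geq2$. They have the form
\[ F_J=\Conf_{k-|J|+1}(M)\times\Sigma_J, \]
where $\Sigma_J$ is the space of injections $y:J\to\R^3$ modulo translations and dilations. It has dimension $3|J|-4$. For $i,j\in J$, the map $p_{ij}$ on $F_J$ gives the point of collision and the direction of $y_j-y_i$. The other maps $p_{ij}$ factor through the first factor.

For a local system $\calE$ on $M\times M$, there is the Gysin sequence
\begin{equation}\label{eq:gysin}
H^2(M\times M;\calE)\to H^2(C;\calE)\to H^0(M;\calE|_M)\stackrel{\delta}{\to}H^3(M\times M;\calE).
\end{equation}
Here $\calE|_M$ is the restriction to the diagonal, and the middle map is integration over the spheres in $\partial C$.

\subsection{Propagators}
\begin{Def}
A \emph{propagator} is a closed form $\omega\in\Omega^2(C;\g\boxtimes\g)$ such that
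\[ \omega|_{\partial C}=\eta\,c+\xi, \]
where $\eta$ is pulled back from a 2-form of integral 1 on $S^2$, and $\xi$ is pulled back from a form in $\Omega^2(M;\g\otimes\g)$.
\end{Def}
The forms $\eta$ and $\xi$ are determined by $\omega$ and are closed. By acyclicity, the outer groups in (\ref{eq:gysin}) vanish for $\calE=\g\boxtimes\g$. So exactly one class in $H^2(C;\g\boxtimes\g)$ has integral $c$. By the K\"unneth formula for $M\times S^2$, it is represented by a propagator.

\begin{Lem}\label{lem:join}
Any two propagators are the restrictions to $\{0\}\times C$ and $\{1\}\times C$ of a closed form $\tilde\omega$ on $[0,1]\times C$ with boundary value $\tilde\eta\,c+\tilde\xi$, where $\tilde\eta$ and $\tilde\xi$ are closed forms on $[0,1]\times S^2$ and $[0,1]\times M$ respectively.
\end{Lem}
\begin{proof}
Write $\omega'-\omega=d\mu$ and $\eta'-\eta=d\gamma$. Then $\xi'-\xi$ is exact on $M\times S^2$, so it is equal to $d\nu$ for a form $\nu$ on $M$. The form $\mu|_{\partial C}-\gamma c-\nu$ is closed. Every class in $H^1(M\times S^2;\g\otimes\g)$ comes from $M$, so we may change $\nu$ to make this form exact. After changing $\mu$ by an exact form, we have $\mu|_{\partial C}=\gamma c+\nu$. Put $\tilde\omega=\omega+d(s\mu)$, $s\in[0,1]$.
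\end{proof}

\section{The invariant $Z_n$ and the main theorems}\label{s:results}

\subsection{Definition of $Z_n$}
Let $\omega_1,\ldots,\omega_{3n}$ be propagators with boundary values $\eta_ec+\xi_e$. For $\beta\in\calG_n$ and an edge $e$, define a map $p_e$ on $\bConf_{2n}(M)$ and a form $\omega_e^\circ$ on its target by
\[ (p_e,\omega_e^\circ)=\begin{cases}(p_{i(e)j(e)},\ \omega_e)&\text{if $e$ is not a self-loop,}\\ (p_{i(e)},\ \xi_e)&\text{if $e$ is a self-loop.}\end{cases} \]
We put
\[ I_\beta=\int_{\bConf_{2n}(M)}\Tr_\beta(p_1^*\omega_1^\circ,\ldots,p_{3n}^*\omega_{3n}^\circ),\qquad
Z_n(M,\g)=\frac{1}{2^{3n}(3n)!}\sum_{\beta\in\calG'_n}I_\beta. \]
The integral depends only on the orbit of $\beta$. Indeed, a transposition of two slots at a vertex changes the signs of both $\sgn(\beta)$ and $f$. A transposition of two vertices changes both $\sgn(\beta)$ and the orientation of $\bConf_{2n}(M)$.

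\begin{Prop}\label{prop:inv}
$Z_n(M,\g)$ does not depend on $\omega_1,\ldots,\omega_{3n}$.
\end{Prop}

\begin{Rem}
Take all $\omega_e$ equal to one propagator that is odd under the exchange of the two points. Then $Z_n=\sum_\Gamma I_\Gamma/|\Aut\,\Gamma|$, the sum being over connected trivalent graphs with $2n$ vertices. This is the usual $(n+1)$-loop invariant of the framed manifold. Axelrod and Singer \cite{AS} use the angular form of a Riemannian metric in place of $\eta$, and compensate for it by the gravitational Chern--Simons term. Replacing $B$ by $\lambda B$ multiplies $Z_n$ by $\lambda^{-n}$, so any other rational normalization of $B$ would serve as well.
\end{Rem}

\subsection{Arithmeticity and growth}
\begin{Thm}\label{thm:main}
Let $\g$ be an acyclic local system of complex semisimple Lie algebras on a closed framed 3-manifold $M$. Let $K$ be a number field over which $\g$ is defined.
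\begin{enumerate}
\item $Z_n(M,\g^\sigma)=\sigma(Z_n(M,\g))$ for every $\sigma\in\Aut(\C)$.
\item $Z_n(M,\g)\in K$. Moreover, there is an integer $D\geq1$ such that $D^n(3n)!\,Z_n(M,\g)$ is an algebraic integer for all $n$.
\item There is a constant $A$ such that $|\sigma(Z_n(M,\g))|\leq A^n\,n!$ for all $n$ and all embeddings $\sigma:K\to\C$.
\end{enumerate}
\end{Thm}

Suppose that $M$ is hyperbolic with holonomy $\rho:\pi_1M\to PSL_2(\C)$. Its invariant trace field is the number field $k=\Q(\mathrm{tr}^2\rho(\gamma)\,;\,\gamma\in\pi_1M)$, which is contained in the trace field. For a complex semisimple Lie algebra $\g_0$, let $\g_{\rm geom}$ be the local system given by $\rho$ and the principal homomorphism $PSL_2\to\Aut(\g_0)$. For $\g_0=\mathfrak{sl}_2$, this is the adjoint system of $\rho$. We shall use the following vanishing theorem (\cite[Ch.~VII, \S6]{BW}). If $F$ is a nontrivial irreducible holomorphic representation of $PSL_2(\C)$ and $\chi$ is a unitary character of $\pi_1M$, then $H^*(M;F\otimes\chi)=0$. Since $\g_0$ is a sum of such representations, $\g_{\rm geom}$ is acyclic.

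\begin{Cor}\label{cor:hyp}
If $M$ is a closed hyperbolic 3-manifold, then $Z_n(M,\g_{\rm geom})$ belongs to the invariant trace field for all $n\geq1$ and all $\g_0$.
\end{Cor}
\begin{proof}
Let $\sigma\in\Aut(\C)$ fix $k$. The representation $\mathrm{Ad}\,\rho$ is irreducible with character $\mathrm{tr}^2\rho-1$. Hence it is conjugate to $\mathrm{Ad}\,\rho^\sigma$ in $GL_3(\C)$. The conjugating matrix preserves the invariant quadratic form up to a scalar, so a multiple of it lies in $SO_3(\C)=PSL_2(\C)$. The principal homomorphism is defined over $\Q$, and therefore $\g_{\rm geom}^\sigma\cong\g_{\rm geom}$. By Theorem~\ref{thm:main}(1), $\sigma$ fixes $Z_n$. The fixed field of $\Aut(\C/k)$ is $k$.
\end{proof}

When the connection is integral, the denominators can be described more precisely.

\begin{Thm}\label{thm:den}
Let $R\subset\C$ be a Dedekind domain or a field. Let $V\subset\g$ be a local system of finitely generated $R$-modules with $V\otimes_R\C=\g$ and $f(V,V,V)\subset R$. Let $d,N\in R$ be nonzero elements such that $d\,c\in V\otimes_RV$ and $N\cdot H^*(M;V)=0$. Then
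\[ 2^{3n}(3n)!\,(dN)^{3n}\,Z_n(M,\g)\in R. \]
\end{Thm}

\subsection{Cyclic coverings}
Let $\kappa:M\to S^1$ be a map that is surjective on $\pi_1$. Let $q_m:M_m\to M$ be the associated $m$-fold cyclic covering, with the induced framing. For $\zeta\in\C^\times$, let $\g_\zeta$ be $\g$ twisted by the character $\zeta^{\kappa}$.

\begin{Thm}\label{thm:cover}
Suppose that $H^*(M;\g_\zeta)=0$ whenever $|\zeta|=1$. Then for each $n$ there are an algebraic number $L_n$ and $0<\theta<1$ such that
\[ Z_n(M_m,q_m^*\g)=mL_n+O(\theta^m)\qquad(m\to\infty). \]
\end{Thm}
By the vanishing theorem above, the hypothesis holds for $\g_{\rm geom}$.

\section{Proof of invariance of $Z_n$}\label{s:inv}

We prove Proposition~\ref{prop:inv}. The cancellations are those of Kontsevich \cite{Ko}. We give the details, since we need them for unrelated propagators on the edges, with twisted coefficients and self-loops.

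Join two systems of propagators by forms $\tilde\omega_e$ as in Lemma~\ref{lem:join}. By Stokes' theorem, the difference of the two values of $\sum_{\beta\in\calG_n}I_\beta$ is a sum of integrals over the faces $[0,1]\times F_J$. Fix $J$. An edge joining two distinct vertices of $J$ carries $\tilde\eta_ec+\tilde\xi_e$ on this face. Expanding the product, we obtain one term for each pair $(\beta,E)$, where $E$ is the set of edges on which $\tilde\eta_ec$ has been chosen. Let $\Gamma_E$ be the graph with vertex set $J$ and edge set $E$. The integrand depends on the factor $\Sigma_J$ only through the direction map
\[ \psi:\Sigma_J\to(S^2)^E. \]
In particular, the term vanishes if $d\psi$ has a kernel at every point. This is the case if $\Gamma_E$ is disconnected, since one component can be translated. So we assume that $\Gamma_E$ is connected.

\subsection{Hidden faces}
Let $|J|\geq3$. Suppose that $\Gamma_E$ has a univalent vertex, or a bivalent vertex whose two edges lead to the same neighbor. That vertex can be moved along the line to its neighbor without changing $\psi$, and the term vanishes.

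Suppose next that all vertices of $\Gamma_E$ are trivalent. Since $\beta$ is connected, $J$ consists of all the vertices and $E$ of all the edges. Then the integrand has degree $6n$ and is pulled back from $[0,1]\times\Sigma_J$, which has dimension $6n-3$. Hence it is zero.

In the remaining case, let $v$ be the smallest bivalent vertex of $\Gamma_E$, and let $a\neq b$ be its neighbors. The two edges at $v$ occupy pairs of slots $\{s_1,s_a\}$ and $\{s_2,s_b\}$, where $s_1,s_2$ are at $v$, $s_a$ is at $a$, and $s_b$ is at $b$. Let $\beta^*$ be $\beta$ followed by the two transpositions $(s_1\,s_b)$ and $(s_a\,s_2)$. Then $\sgn(\beta^*)=\sgn(\beta)$. In both graphs, the same two pairs of slots receive the symmetric tensor $c$. The map
\[ y_v\mapsto y_a+y_b-y_v \]
is an orientation reversing involution of an open subset of full measure in $\Sigma_J$. It exchanges $y_a-y_v$ with $y_v-y_b$, and $y_b-y_v$ with $y_v-y_a$. Therefore it takes the integrand of $(\beta^*,E)$ to that of $(\beta,E)$. Since $\beta^{**}=\beta$, these terms cancel in pairs.

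\subsection{Principal faces}
Let $|J|=2$, so that $\Sigma_J=S^2$. If $|E|\geq2$, then the product of the forms $\tilde\eta_e$ has degree at least 4 on $[0,1]\times S^2$, and is zero. So let $E=\{e\}$. Fix the slots of $e$ and all the half-edges at vertices outside $J$. There are 24 ways to put the other four half-edges in the four free slots at $J$. All of them give connected graphs, since the result of contracting $e$ is the same.

These 24 terms involve the same forms. Indeed, an edge $e'$ with both ends among the four half-edges carries $\tilde\xi_{e'}$, whether it is a self-loop or is parallel to $e$. The terms differ only in $\sgn(\beta)$ and in the order in which the four tensor factors are inserted in $B([\cdot,\cdot],[\cdot,\cdot])$. Their sum is zero by (\ref{eq:jacobi}). This proves Proposition~\ref{prop:inv}.\qed

\section{$Z_n$ as a count of graphs}\label{s:count}

\subsection{Propagating chains}\label{ss:chain}
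Fix a finite good cover $\mathscr U$ of $M$, a fine smooth triangulation of $M$ with 1-skeleton $T$, and a point $v\in S^2$. Put
\[ S_\partial=(M\times\{v\})\cup(T\times S^2)\subset\partial C. \]
Take a thin collar $\partial C\times[0,1]$, and let $C'$ be the closure of its complement in $C$. Choose a fine smooth triangulation of $C'$ in which $S_\partial\times\{1\}$ is a subcomplex. We define
\[ S=(S_\partial\times[0,1])\cup(\text{the 4-skeleton of }C'). \]
This is a cell complex whose cells are simplices and prisms. Its open cells in the interior of $C$ have codimension at least 2 in $C$. Those in $\partial C$ have codimension at least 2 in $\partial C$. We make the choices so fine that each edge of $T$, and each of the two projections to $M$ of a cell of $S$, lies in a member of $\mathscr U$.

\begin{Lem}\label{lem:chain}
Let $\calE$ be a local system of modules on $M\times M$. Let $u$ be a parallel section of $\calE|_M$ with $\delta(u)=0$. Then there are a cellular 4-cycle $P$ of $(S,S_\partial)$ and a 1-cycle $Q$ of $T$, with coefficients in $\calE$ and $\calE|_M$, such that
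\[ \partial P=u\,(M\times\{v\})+Q\times S^2. \]
\end{Lem}
\begin{proof}
By (\ref{eq:gysin}), some class in $H^2(C;\calE)$ has integral $u$. By the K\"unneth formula, its restriction to $\partial C$ is dual to a cycle $z$ of the stated form. Represent the dual of the class by a simplicial 4-cycle of $(C',\partial C')$. Its boundary is homologous to $z\times\{1\}$ in $\partial C'$. We make it equal to $z\times\{1\}$ by adding a 4-chain of $\partial C'$, and then attach $z\times[0,1]$.
\end{proof}

If $\calE=\g\boxtimes\g$ and $u=c$, we call $(P,Q)$ a \emph{propagating chain}.

\subsection{General position}
Choose finitely many vector fields on $C$ of the following three kinds.
\begin{enumerate}
\item Extensions of fields $(X,0)$ on $M\times S^2$, where the fields $X$ span $TM$.
\item Extensions of fields $(0,Y)$, where $Y$ runs over a basis of $\mathfrak{so}(3)$.
\item Fields $rW$, where $r$ is a defining function of $\partial C$ and the fields $W$ span $TC$.
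\end{enumerate}
Let $g_a$ be the composition of their flows for the times $a=(a_1,a_2,\ldots)$. On the boundary, $g_a$ is the product of a diffeomorphism $\varphi_a$ of $M$ and a rotation of $S^2$.

Let $a$ range over a small ball $\mathscr B$ around $0$. Then $a\mapsto\varphi_a(x)$ is a submersion to $M$ for each $x\in M$. For $z\in\partial C$, the map $a\mapsto g_a(z)$ is a submersion to $\partial C$. For $z$ in the interior, it is a submersion to $C$. To see the last claim, note that the derivatives of $g_a$ in the parameters of the third kind are vector fields vanishing on $\partial C$. They have the form $rW^a$, where $W^a$ depends smoothly on $a$ and $W^0=W$. By compactness, the fields $W^a$ still span $TC$ for small $a$. We take $\mathscr B$ so small that the projections of the moved cells stay in the same members of $\mathscr U$ as before.

For $a^1,\ldots,a^{3n}\in\mathscr B$ and $\beta\in\calG_n$, put $S_e^\circ=\varphi_{a^e}(T)$ if $e$ is a self-loop, and $S_e^\circ=g_{a^e}(S)$ otherwise. We define
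\[ X_\beta=\bigcap_{e=1}^{3n}p_e^{-1}(S_e^\circ)\subset\bConf_{2n}(M). \]

\begin{Lem}\label{lem:generic}
For almost all $(a^1,\ldots,a^{3n})$, every $X_\beta$ is a finite subset of $\Conf_{2n}(M)$. At each $x\in X_\beta$, the points $p_e(x)$ lie in open cells of codimension 2, and the intersection is transversal.
\end{Lem}
\begin{proof}
Fix $\beta$ and an open stratum $F$ of $\bConf_{2n}(M)$. Each $p_e$ maps $F$ into $M$, into $\partial C$, or into the interior of $C$. For each $e$, fix an open cell $\sigma_e$ of $T$ or $S$ in that manifold. The parameters $a^e$ are independent and move the cells submersively. By Sard's theorem, for almost all parameters the map $(p_e)_e$ on $F$ is transversal to the product of the moved cells. The preimage has dimension
\[ \dim F-\sum_e\mathrm{codim}\,\sigma_e\leq\dim F-6n. \]
So it is empty unless $F=\Conf_{2n}(M)$ and all the codimensions are 2. There are only finitely many choices of $\beta$, $F$ and the cells. Cells of codimension 2 in $C$ or $M$ are open in $S$ or $T$. Hence the compact set $X_\beta$ is discrete.
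\end{proof}

We fix such parameters. They depend on $n$, but not on $\g$. A point $x\in X_\beta$ is a placement of the vertices of $\beta$ in $M$ in which each edge satisfies its own incidence condition. Let $\ve(x)=\pm1$ be its intersection sign.

\subsection{The counting formula}
Let $(P,Q)$ be a propagating chain. Move it by the isotopy $g_{sa^e}$, $0\leq s\leq1$, carrying the coefficients by parallel transport. Since $c$ is parallel, we get a relative cycle $P_e$ with
\[ \partial P_e=c\,(M\times\{v_e\})+Q_e\times S^2, \]
where $v_e\in S^2$ and $Q_e=\varphi_{a^e}(Q)$. For $x\in X_\beta$, let $w_e(x)$ be the coefficient at $p_e(x)$ of $Q_e$ if $e$ is a self-loop, and of $P_e$ otherwise.

\begin{Prop}\label{prop:count}
For every propagating chain,
\[ Z_n(M,\g)=\frac{1}{2^{3n}(3n)!}\sum_{\beta\in\calG'_n}\ \sum_{x\in X_\beta}\ve(x)\,\Tr_\beta\bigl(w_1(x),\ldots,w_{3n}(x)\bigr). \]
\end{Prop}
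\begin{proof}
Choose open neighborhoods $U_e\subset C$ of $g_{a^e}(S)$ and $U'_e\subset M$ of $\varphi_{a^e}(T)$ with $U'_e\times S^2\subset U_e$. By Lemma~\ref{lem:generic} and compactness, we can take them so thin that, for every $\beta$, the intersection of the corresponding $3n$ preimages misses $\partial\bConf_{2n}(M)$.

Let $\xi_e$ be a closed form with compact support in $U'_e$ that represents the dual class of $Q_e$ in $H^2_c(U'_e)$. Let $\eta_e$ be a form of integral 1 supported so near $v_e$ that $M\times\mathrm{supp}\,\eta_e\subset U_e$. Let $\omega_e$ be a closed form with compact support in $U_e$ that represents the dual class of $P_e$ in $H^2_c(U_e)$. Both $\omega_e|_{\partial C}$ and $\eta_ec+\xi_e$ represent the dual class of $\partial P_e$ in $H^2_c(U_e\cap\partial C)$. So their difference is $d\mu$, where $\mu$ has compact support in $U_e\cap\partial C$. Extend $\mu$ with compact support in $U_e$ and subtract $d\mu$ from $\omega_e$. Then $\omega_e$ is a propagator.

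By Proposition~\ref{prop:inv}, we may compute $Z_n$ with these propagators. The integrand of $I_\beta$ vanishes near the boundary. Its class relative to the boundary is the image of a class in
\[ H^{6n}\bigl(\bConf_{2n}(M),\ \bConf_{2n}(M)\setminus X_\beta;\ \C\bigr), \]
namely of $\Tr_\beta$ applied to the cup product of the pullbacks of the dual classes. By excision, its value on the fundamental class is a sum over the points $x\in X_\beta$. Near $p_e(x)$, the $e$-th dual class is $w_e(x)$ times the Thom class of a cell. By transversality, the product of the pulled back Thom classes has the value $\ve(x)$. This gives the formula.
\end{proof}

\subsection{Arithmetic consequences}
\begin{Lem}\label{lem:kill}
Let $V,V'$ be local systems of finitely generated projective modules over a Dedekind domain or a field $R$. If $N\in R$ annihilates $H^*(M;V)$, then it annihilates $H^*(M\times M;V\boxtimes_RV')$.
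\end{Lem}
\begin{proof}
The simplicial cochain complex $C^*(M;V)$ consists of projective modules over a hereditary ring. So it is the direct sum of the two-term complexes $B^i\subset Z^i$ of coboundaries and cocycles. Since $NZ^i\subset B^i$, multiplication by $N$ is null-homotopic. The same then holds on $C^*(M;V)\otimes_RC^*(M;V')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:den}]
The stalks of $V$ are torsion free, hence projective. By Lemma~\ref{lem:kill}, we have $\delta(Nd\,c)=0$ for $\calE=V\boxtimes_RV$. Lemma~\ref{lem:chain} gives a pair $(P,Q)$ with coefficients in $\calE$, and $(dN)^{-1}(P,Q)$ is a propagating chain. For this chain, each trace in Proposition~\ref{prop:count} lies in $(dN)^{-3n}R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
Applying $\sigma$ to the coefficients of a propagating chain for $\g$ gives one for $\g^\sigma$. The sets $X_\beta$ and the signs are the same for both systems. So (1) follows from Proposition~\ref{prop:count}.

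Write $\g=V\otimes_K\C$. Then $V$ is acyclic, and Lemma~\ref{lem:chain} gives a propagating chain $(P,Q)$ with coefficients in $V\boxtimes_KV$. It does not depend on $n$. Choose a parallel $K$-basis of $V$ on each member of $\mathscr U$. Consider the coordinates of the coefficients of $P$ and $Q$, the entries of the transition matrices, and the coordinates of $f$. These are finitely many elements of $K$. Let $D_0$ be a common denominator for them.

By the choice of $\mathscr B$, moving a cell does not change the coordinates of its coefficient. Thus each trace in Proposition~\ref{prop:count} is a signed sum of products of $11n$ of these elements: one for each edge, one transition entry for each half-edge, and one for each vertex. Hence (2) holds with $D=8D_0^{11}$.
\end{proof}

\section{Growth of the coefficients}\label{s:growth}

\begin{Prop}\label{prop:bound}
Let $\omega$ be a propagator, and put $\omega_e=\omega$ for all $e$. There is a constant $A_0$ such that $|I_\beta|\leq A_0^n$ for all $n$ and all $\beta\in\calG_n$.
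\end{Prop}
\begin{proof}
By the Nash--Tognoli theorem \cite{To}, we may assume that $M$ is a nonsingular real algebraic subset of some $\R^\ell$. Let $h$ be a polynomial with zero set $M$, and put $b=\max(2,\deg h)$. The map
\[ (x,y)\mapsto(x,u,r),\qquad r=|y-x|,\quad u=(y-x)/r, \]
extends to a smooth embedding of $C$ in $\R^{2\ell+1}$. Let $z_1,\ldots,z_{2\ell+1}$ be its coordinates, and choose $L$ with $|z_\alpha|\leq L$ on $C$. The differentials $dz_\alpha$ span $T^*C$, so we can write
\[ \omega=\sum_{\alpha,\alpha'}\omega_{\alpha\alpha'}\,dz_\alpha\wedge dz_{\alpha'} \]
with smooth sections $\omega_{\alpha\alpha'}$ of $\g\boxtimes\g$. We write $\xi$ in the same way in the coordinates of $\R^\ell$. Fix a Hermitian metric on the bundle $\g$, not necessarily parallel. Let $A_1$ bound the norms of $f$ and of all these sections.

The integrand of $I_\beta$ is now a sum of at most $(2\ell+1)^{6n}$ terms of the form $\phi\cdot\Phi^*d\mathrm{vol}$. Here $|\phi|\leq A_1^{5n}$ by the Cauchy--Schwarz inequality, and
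\[ \Phi:\Conf_{2n}(M)\to[-L,L]^{6n} \]
lists two of the coordinates for each edge. By the area formula,
\[ \int_{\Conf_{2n}(M)}|\Phi^*d\mathrm{vol}|=\int_{[-L,L]^{6n}}\#\Phi^{-1}(w)\,dw. \]

Let $w$ be a regular value. Introduce variables $x_i\in\R^\ell$ for the vertices, and $(u_e,r_e)\in\R^\ell\times\R$ for the edges that are not self-loops. Consider the real algebraic set given by
\[ h(x_i)=0,\qquad x_{j(e)}-x_{i(e)}=r_eu_e,\qquad |u_e|^2=1, \]
together with the $6n$ linear equations that express $\Phi=w$. A point of $\Phi^{-1}(w)$ gives a solution in which the $x_i$ are distinct and all $r_e$ are positive. Nearby solutions have the same properties, so they also come from $\Phi^{-1}(w)$. Since $w$ is regular, our solution is isolated.

By Milnor's theorem \cite{Mi}, a subset of $\R^\nu$ defined by polynomial equations of degree at most $b$ has at most $b(2b-1)^{\nu-1}$ components. In our case $\nu\leq(5\ell+3)n$. Therefore
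\[ |I_\beta|\leq(2\ell+1)^{6n}\,A_1^{5n}\,(2L)^{6n}\,(2b)^{(5\ell+3)n}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By Proposition~\ref{prop:bound} and (\ref{eq:number}), we have $|Z_n(M,\g)|\leq(3^6A_0)^n\,n!$. Extend each of the finitely many embeddings $K\to\C$ to an automorphism $\sigma$ of $\C$. Apply the same estimate to $\g^\sigma$ and use (1).
\end{proof}

\section{Cyclic coverings}\label{s:cover}

\subsection{Pushing forward a local system}
Let $q:M'\to M$ be a connected finite covering such that $q^*\g$ is acyclic, and put $\g'=q_*q^*\g$. The stalk $\g'_x$ is the direct sum of copies of $\g_x$ indexed by $q^{-1}(x)$. Its tensors $c$ and $f$ are the sums of those of the summands.

\begin{Lem}\label{lem:push}
$Z_n(M',q^*\g)=Z_n(M,\g')$.
\end{Lem}
\begin{proof}
Let $\omega$ be a propagator on $M'$. Its values at all pairs of lifts of $(x,y)$ define a form on $C$ with coefficients in $\g'\boxtimes\g'$. Near the diagonal, the pairs of lifts in the same sheet give the boundary value $\eta c+\xi$. The other pairs give forms that are smooth across the diagonal, whose boundary values are pulled back from $M$. So we obtain a propagator on $M$. In $\Tr_\beta$, the tensor $f$ sums over the lifts of each vertex. Hence the two integrals for $\beta$ agree, their domains differing by a set of measure zero.
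\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}
Write $\g=V\otimes_K\C$ with $K$ a number field, and put $\Lambda=K[t^{\pm1}]$. As in \cite{Wa1}, let $\calL$ be the local system of rank one over $\Lambda$ on $M\times M$ whose stalk at $(x,y)$ is spanned by the homotopy classes of paths in $S^1$ from $\kappa(x)$ to $\kappa(y)$. Its restriction to the diagonal is $\Lambda$.

The system $\calE=(V\boxtimes_KV)\otimes_K\calL$ is the exterior tensor product over $\Lambda$ of $V[t^{\pm1}]$ twisted by $t^{-\kappa}$ and by $t^{\kappa}$. By the hypothesis and the universal coefficient theorem, the cohomology of the first factor is annihilated by a polynomial $\Delta(t)\in\Lambda$ without zeros on the unit circle. By Lemmas~\ref{lem:kill} and~\ref{lem:chain}, there is a pair $(P,Q)$ with coefficients in $\calE$ for $u=\Delta(t)\,c$.

Let $\g'=q_{m*}q_m^*\g$. It is the sum of the systems $\g_\zeta$ with $\zeta^m=1$, so it is acyclic. Send a path to the sum of the $m$ pairs of sheets that its lifts connect. This defines a map $\calE/(t^m-1)\to\g'\boxtimes\g'$, which takes $c$ to the tensor $c$ of $\g'$. The polynomial $\Delta$ is invertible modulo $t^m-1$. Thus the image of $\Delta^{-1}(P,Q)$ is a propagating chain for $\g'$, for every $m$.

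For each $x\in X_\beta$, choose lifts to $\R$ of the $2n$ points $\kappa(x_i)$. They identify the stalks of $\calL$ with $\Lambda$, and the sheets over each $x_i$ with $\Z/m$. Using a separate variable $t_e$ for the coefficient $w_e(x)$ of $(P,Q)$, we define
\[ F_\beta=\frac{\sum_{x\in X_\beta}\ve(x)\,\Tr_\beta(w_1(x),\ldots,w_{3n}(x))}{\Delta(t_1)\cdots\Delta(t_{3n})}
=\sum_{k\in\Z^{3n}}a_{\beta,k}\,t_1^{k_1}\cdots t_{3n}^{k_{3n}}. \]
The right side is the Fourier expansion on the unit torus. The rational function $F_\beta$ does not depend on $m$, and $|a_{\beta,k}|=O(\theta_0^{|k_1|+\cdots+|k_{3n}|})$ for some $\theta_0<1$.

Let $\mathcal B_\beta\subset\Z^{3n}$ be the lattice of coboundaries of the graph $\beta$. In the trace for $\g'$, the monomial with exponent $k$ contributes the number of $s\in(\Z/m)^{2n}$ such that $s_{j(e)}-s_{i(e)}\equiv k_e$ for all $e$. Since $\beta$ is connected, this number is $m$ if $k\in\mathcal B_\beta+m\Z^{3n}$, and is zero otherwise. By Lemma~\ref{lem:push} and Proposition~\ref{prop:count},
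\[ Z_n(M_m,q_m^*\g)=\frac{m}{2^{3n}(3n)!}\sum_{\beta\in\calG'_n}\ \sum_{k\in\mathcal B_\beta+m\Z^{3n}}a_{\beta,k}. \]
If such a $k$ is not in $\mathcal B_\beta$, then its signed sum around some simple cycle of $\beta$ is a nonzero multiple of $m$. So $\sum_e|k_e|\geq m$, and these terms have an exponentially small total. This proves the estimate with
\[ L_n=\frac{1}{2^{3n}(3n)!}\sum_{\beta\in\calG'_n}\ \sum_{k\in\mathcal B_\beta}a_{\beta,k}. \]

It remains to show that $L_n$ is algebraic. Over $\overline\Q$, the function $1/\Delta(t)$ is a linear combination of monomials and of functions $(1-\lambda t^{\pm1})^{-j}$ with $|\lambda|<1$. Therefore $L_n$ is a $\overline\Q$-linear combination of sums
\[ \sum_kp(k)\prod_e\lambda_e^{|k_e|}. \]
Here $p$ is a polynomial with rational coefficients, the $\lambda_e$ are algebraic with $|\lambda_e|<1$, and $k$ runs over the lattice points of a rational polyhedron contained in an orthant. Such a sum is a rational function of the $\lambda_e$ with rational coefficients, whose denominator is a product of factors $1-(\text{a nonconstant monomial})$ (\cite{Ba}). Hence its value is algebraic.\qed

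\section{Concluding remarks}

\subsection{Unitary and hyperbolic connections}
Suppose that a Galois conjugate of the holonomy of a closed hyperbolic manifold is conjugate into $SO(3)$. This happens for every arithmetic manifold whose invariant trace field has degree greater than 2. By Theorem~\ref{thm:main}(1), the perturbative series at the hyperbolic connection is then Galois conjugate, term by term, to the series of the compact gauge theory at that unitary connection.

\subsection{What remains open}
Our theorems concern closed manifolds and the series defined by configuration space integrals. The conjecture of \cite{DGLZ} was also stated for knot complements, which we do not treat. We do not identify $Z_n$ with the coefficients of a state integral or with the asymptotics of quantum invariants. Theorem~\ref{thm:main}(3) gives convergence of the Borel transform near the origin, but not its analytic continuation. The factor $(3n)!$ in the denominators comes from labeling the edges, and we do not expect it to be optimal.

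\end{document}
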